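\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\wt}{\widetilde}
\newcommand{\CC}{\mathcal C}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exmp}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rems}[equation]{Remarks}

\title{Complete Reducibility and Closed Orbits over Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over a field $k$. We extend the equivalence of complete reducibility, strong reductivity and closedness of orbits to arbitrary $k$ and to rational points of arbitrary affine $G$-varieties; the orbit in question is the one over $k((t))$, with its $t$-adic topology. These conditions are insensitive to separable field extensions, and when they fail there is an optimal destabilizing cocharacter over $k$. No assumption on the stabilizer is needed. It follows that every destabilizing locus in the spherical building of $G$ is completely reducible or has radius at most $\pi/2$. We show that this alternative fails for general convex subsets, which answers a question of Kleiner and Leeb.
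\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a field $k$. A subgroup $H$ is \emph{$G$-completely reducible over $k$} ($G$-cr over $k$), in the sense of Serre \cite{serre}, if each parabolic $k$-subgroup containing $H$ has a Levi $k$-subgroup containing $H$. For algebraically closed $k$, Bate, Martin and R\"ohrle \cite[Thm.~3.1]{BMR} identified this notion with Richardson's strong reductivity \cite{rich}. Consequently, the subgroup topologically generated by a tuple $v\in G^n$ is $G$-cr exactly when the orbit of $v$ is closed. When the orbit is not closed, the theory of Kempf, Rousseau and Hesselink \cite{kempf,rousseau,hess} supplies a canonical parabolic subgroup that witnesses the failure. Much of the force of the theorem comes from this fact.

In this paper we establish the whole of this picture for an arbitrary field and a $k$-point $v$ of an arbitrary affine $G$-variety. The difficulty lies with imperfect fields, where Zariski closedness is the wrong condition. For instance, if $k$ has characteristic $p$ and $a\notin k^p$, then the companion matrix of $X^p-a$ acts irreducibly on $k^p$, but its conjugacy class is not closed.

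A substitute was introduced in \cite{BMRT}: the orbit $G(k)\cdot v$ is \emph{cocharacter-closed} if it contains every limit of $v$ along a $k$-cocharacter. For generating tuples this characterizes $G$-complete reducibility over $k$ \cite[Thm.~5.9]{BMRT}. The closest earlier work to ours is that of Bate, Herpel, Martin and R\"ohrle. They proved that cocharacter-closedness ascends along separable algebraic extensions, and from the centralizer of a $k$-torus fixing $v$ to $G$, in each of the following situations:
\begin{itemize}
\item the reduced stabilizer of $v$, or one of its maximal tori, is defined over $k$ \cite[Thms.~1.5, 5.7]{BHMR1};
\item the identity component of that stabilizer is nilpotent, or all simple factors of $G$ have rank one \cite[Thm.~1.3]{BHMR2};
\item the cocharacters along which $v$ has a limit form a subcomplex of the building \cite[Thm.~1.1]{BHMR2}.
\end{itemize}
The last case covers subgroups (see also \cite{BMRsep}) and rests on the case-by-case proof of Tits' Centre Conjecture \cite{MT,LRC,RC}. Whether there is an optimality theory over arbitrary fields is recorded as an open problem in \cite[\S1]{BHMR2}.

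Our main result, Theorem \ref{main}, needs none of these hypotheses, allows transcendental separable extensions, and restores a criterion in terms of closed orbits. In particular, a subgroup topologically generated by $h_1,\dots,h_n\in G(k)$ is $G$-cr over $k$ if and only if the $G(k((t)))$-orbit of $(h_1,\dots,h_n)$ is $t$-adically closed. For earlier results on closed orbits over local fields, see \cite{birkes,bremigan} in characteristic zero and \cite{parreau} for tuples. Theorem \ref{opt} provides the optimal cocharacters. As an application we carry the results of \cite{BMR} on normalizers and centralizers over to arbitrary fields (Theorem \ref{cent}).

The new ingredient is Proposition \ref{smooth}. By repeatedly extracting $p$th roots in the coordinate ring of $G$, we replace $v$ canonically by a point that has the same limits over $k$ and a \emph{smooth} stabilizer. Kempf's method then applies to the boundary of the new orbit. The proofs are uniform and do not use the Centre Conjecture.

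In terms of buildings, our results say that the convex set attached to $v$ is completely reducible or lies in a ball of radius $\pi/2$ centred in the set. This proves the strong Centre Conjecture \cite[Conj.~2.10]{BMRstrong} for all such sets (Theorem \ref{centre}). The natural next statement is the same alternative for \emph{every} convex subset of a spherical building. This is Question 1.5 of Kleiner and Leeb \cite{KL}; positive cases are in \cite{RC2}. Theorem \ref{counter} shows that the answer is negative. The weaker fixed-point form of the conjecture, for general convex sets, is not settled here.

Section \ref{s:prelim} fixes notation and treats smooth stabilizers, and Section \ref{s:smooth} reduces to that case. Section \ref{s:cr} contains the main theorem and its consequences. Buildings are the subject of Section \ref{s:build}, and non-connected groups of Section \ref{s:noncon}.

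\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We write $k_s$ and $\overline k$ for separable and algebraic closures of $k$. Separable extensions need not be algebraic. In characteristic $p>0$ we use Mac Lane's criterion: $K/k$ is separable if and only if elements of $k$ that are linearly independent over $k^p$ remain so over $K^p$. For example, $k((t))/k$ is separable.

Until Section \ref{s:noncon}, $G$ is connected. Throughout, $V$ is an affine $k$-scheme of finite type with a $G$-action, $v\in V(k)$, and $G_v$ is the scheme-theoretic stabilizer. The closure of $G_v(k_s)$ is a smooth $k$-subgroup containing every $k$-torus of $G_v$. Hence all maximal $k$-tori of $G_v$ have the same dimension. Our general reference is \cite{CGP}.

\subsection{Cocharacters and limits}
Let $Y_k(G)$ be the set of $k$-cocharacters of $G$. Each $\lambda\in Y_k(G)$ determines a parabolic subgroup $P_\lambda=L_\lambda\ltimes U_\lambda$ and a projection $c_\lambda:P_\lambda\to L_\lambda$. All parabolic $k$-subgroups arise in this way, and the Levi $k$-subgroups of $P_\lambda$ are the $U_\lambda(k)$-conjugates of $L_\lambda$.

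The \emph{class} of $\lambda$ is its orbit under $P_\lambda(k)$. Each maximal split torus of $P_\lambda$ contains exactly one member of the class, so commuting members of a class are equal. Any two parabolic $k$-subgroups share a maximal split torus, so any two classes have commuting representatives.

Put
\[
\Lambda_k(v)=\{\lambda\in Y_k(G)\mid v_\lambda:=\lim_{t\to0}\lambda(t)\cdot v\text{ exists}\}.
\]
For $\lambda\in\Lambda_k(v)$ and $g\in P_\lambda(k)$ we have
\begin{equation}\label{limit}
(g\cdot v)_\lambda=c_\lambda(g)\cdot v_\lambda ,
\end{equation}
so $\Lambda_k(v)$ is a union of classes. We say that $\lambda\in\Lambda_k(v)$ \emph{splits $v$} if $v_\lambda\in U_\lambda(k)\cdot v$. By \eqref{limit}, this means that some member of the class of $\lambda$ fixes $v$.

\begin{defn}
The point $v$ is \emph{$G$-cr over $k$} if every $\lambda\in\Lambda_k(v)$ splits $v$. Given a maximal $k$-torus $S$ of $G_v$, we call $v$ \emph{strongly reductive over $k$} if every $\lambda\in\Lambda_k(v)$ that commutes with $S$ takes values in $S$.
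\end{defn}

Theorem \ref{main} will show that the choice of $S$ is immaterial. We recover the usual notions for subgroups in Subsection \ref{sub:subgroups}.

\subsection{The vector building}
Fix a rational positive definite form on the cocharacter lattice of a maximal $k$-torus, invariant under the Weyl group and the Galois group. It defines compatible conjugation-invariant norms $\|\ \|$ on $Y_K(G)$ for all extensions $K/k$. Classes of real cocharacters form the \emph{vector building} $X_k(G)$. Its apartments are the spaces $Y(T)\otimes\mathbb R$, for $T$ a maximal split torus. The sum $x+y$ and the inner product $(x,y)$ of two points are computed in any apartment containing both.

The unit sphere $\Delta_k(G)$, with $\cos d(x,y)=(x,y)$, is the spherical building of $G$, joined with a sphere if $G$ has a non-trivial central split torus. A subset is \emph{convex} if it contains the geodesic between any two of its non-opposite points, and \emph{completely reducible} if it contains an opposite of each of its points. See \cite[\S3]{BHMR2} and \cite{edifices} for details.

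\subsection{Points with smooth stabilizer}
The following is a variant of \cite[Thm.~3.3]{BMRT} and of the conjugacy results in \cite{BHMR1}.

\begin{lem}\label{split}
Suppose $G_v$ is smooth and $\lambda\in\Lambda_k(v)$. If $v_\lambda\in G(\overline k)\cdot v$, then $\lambda$ splits $v$.
\end{lem}

\begin{proof}
Put $w=v_\lambda$ and work first over $\overline k$. Since $U_\lambda P_{-\lambda}$ is open in $G$, the set $U_\lambda P_{-\lambda}\cdot w$ is an open neighbourhood of $w$ in the orbit. It is stable under $\lambda$, so it contains $v$. Write $v=uq\cdot w$ with $u\in U_\lambda$ and $q\in P_{-\lambda}$. By \eqref{limit}, the point $u^{-1}\cdot v=q\cdot w$ has limit $w$ along $\lambda$ and also has a limit along $-\lambda$. A morphism $\mathbb P^1\to V$ is constant, so $u^{-1}\cdot v=w$.

Thus the $k$-scheme $\{u\in U_\lambda\mid u\cdot w=v\}$ is a torsor under $U_\lambda\cap G_w$. The group $G_w$ is smooth, being geometrically conjugate to $G_v$, and it contains the image of $\lambda$. So $U_\lambda\cap G_w$ is a smooth connected $k$-split unipotent group \cite[Props.~2.1.8, 2.1.10]{CGP}. Torsors under such a group have $k$-points.
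\end{proof}

\section{Smoothing the Stabilizer}\label{s:smooth}

\begin{prop}\label{smooth}
There are an affine $G$-variety $\wt V$, a point $\wt v\in\wt V(k)$ and a $G$-morphism $\pi:\wt V\to V$ with $\pi(\wt v)=v$, whose formation commutes with separable field extensions, such that the following hold.
\begin{itemize}
\item[(i)] The orbit of $\wt v$ is open and dense, and $G_{\wt v}$ is smooth.
\item[(ii)] The map $\pi$ is injective on $\wt V(k)$, and $\Lambda_k(x)=\Lambda_k(\pi(x))$ for all $x\in\wt V(k)$.
\item[(iii)] If $k$ is complete for a discrete valuation, then a sequence in $\wt V(k)$ converges whenever its image in $V(k)$ does.
\end{itemize}
\end{prop}

In characteristic zero the orbit closure of $v$ will do, so in this section we assume that $k$ has characteristic $p>0$. Put $A=k[G]$. By a \emph{$G$-subalgebra} we mean a finitely generated $k$-subalgebra $R\subseteq A$ stable under left translations. Evaluation at $1$ is a $k$-point of $\Spec R$; let $H_R$ be its stabilizer. The orbit $G/H_R$ is open and dense in $\Spec R$, so the fraction field of $R$ is $k(G/H_R)$.

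Choose a basis $(a_i)$ of $k$ over $k^p$ containing $1$. Since $k(G)/k$ is separable, each $f\in kA^p$ is uniquely a finite sum
\begin{equation}\label{components}
f=\sum_i a_if_i^p,\qquad f_i\in A .
\end{equation}
Call the $f_i$ the \emph{components} of $f$. Let $R'$ be the $k$-algebra generated by the components of all $f\in R\cap kA^p$. Equivalently, $R'$ is the smallest $k$-subalgebra $B\subseteq A$ with
\begin{equation}\label{prime}
R\cap kA^p\subseteq kB^p .
\end{equation}
So $R'$ does not depend on the basis. (Components with respect to a basis of a field extension are used in a related way in \cite[Lem.~2.16]{BMRT}, to pass from geometric points to rational ones.)

\begin{lem}\label{step}
If $R$ is a $G$-subalgebra, then $R'$ is a $G$-subalgebra containing $R$, and its formation commutes with separable field extensions.
\end{lem}

\begin{proof}
Each $f\in R$ is a component of $f^p$, so $R\subseteq R'$. The algebra $R$ is finite over the finitely generated algebra $kR^p$. Hence the intermediate algebra $R\cap kA^p$ is finitely generated. By \eqref{prime}, the components of a finite generating set generate $R'$.

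Let $K/k$ be separable. We have $KA_K^p=K\otimes_k kA^p$, so $R_K\cap KA_K^p$ is the $K$-span of $R\cap kA^p$. The family $(a_i)$ extends to a basis of $K$ over $K^p$, so the non-zero components of elements of $R\cap kA^p$ are unchanged. Thus $(R_K)'=(R')_K$. Finally, \eqref{prime} shows that $(R_{k_s})'$ is stable under the dense subgroup $G(k_s)$, so $R'$ is $G$-stable.
\end{proof}

\begin{lem}\label{stop}
If $H_{R'}=H_R$ as subgroup schemes, then $H_R$ is smooth.
\end{lem}

\begin{proof}
Put $H=H_R$. Both $R$ and $R'$ have fraction field $E=k(G/H)$. Differentiating left translation gives an action of $\mathfrak g=\Lie G$ on $A$ by derivations, which preserve $R$ and span $\Der_k(A)$ over $A$. Since $G$ is smooth, their common kernel in $A$ is $kA^p$.

Suppose $r/s\in E$ is killed by $\mathfrak g$, where $r,s\in R$. Then so is $rs^{p-1}$, whence
\[
rs^{p-1}\in R\cap kA^p\subseteq kR'^{\,p}\subseteq kE^p .
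\]
Dividing by $s^p$, we see that the field of constants of $\mathfrak g$ in $E$ is $kE^p$.

The $E$-span $D$ of the image of $\mathfrak g$ in $\Der_k(E)$ is closed under brackets and, by the formulas of Jacobson and Hochschild, under $p$th powers. By Jacobson's theorem \cite[Ch.~IV, \S8]{jacobson}, a finite-dimensional $E$-space of derivations with these properties consists of all the derivations of $E$ that kill its field of constants. Hence $D=\Der_k(E)$. So $\mathfrak g$ spans the tangent space of $G/H$ generically, and by homogeneity everywhere. Therefore $\dim\Lie H=\dim G-\dim G/H=\dim H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $R_0$ be the image of $k[V]$ in $A$ under pull-back by $g\mapsto g\cdot v$, and put $R_{j+1}=R_j'$. The closed subschemes $H_{R_j}$ of $G$ form a descending chain, which must become stationary. By Lemma \ref{stop}, there is a least $n$ with $H_{R_n}$ smooth. Let $\wt V=\Spec R_n$, let $\wt v$ be evaluation at $1$, and let $\pi$ be the natural map. Then (i) holds, and Lemma \ref{step} gives compatibility with separable extensions.

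Since $\Spec R_0\to V$ is a closed immersion, it suffices to check (ii) and (iii) for each map $\Spec R'\to\Spec R$. The algebra $R'$ is generated by the $f_i$ occurring in finitely many relations \eqref{components} with $f\in R$. At a $k$-point $x$, the value $f(x)=\sum a_if_i(x)^p$ determines each $f_i(x)$. This proves injectivity.

For $z_i\in k((t))$, leading terms cannot cancel in $\sum a_iz_i^p$, so
\[
\ord_t\sum_i a_iz_i^p=p\min_i\ord_t z_i .
\]
Taking $z_i=f_i(\lambda(t)\cdot x)$, we see that $x$ has a limit along $\lambda\in Y_k(G)$ as soon as its image does. The converse is clear, so (ii) holds.

If $k$ is complete, then so is $k^p$, and all norms on a finite-dimensional $k^p$-space are equivalent. Thus for each finite set of indices there is $\delta>0$ with
\begin{equation}\label{estimate}
\Big|\sum_i a_iz_i^p\Big|\geq\delta\max_i|z_i|^p\qquad(z_i\in k).
\end{equation}
So if the sequence $f(x_m)$ is Cauchy, then so is each sequence $f_i(x_m)$. This gives (iii).
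\end{proof}

\begin{exmp}
Let $G=\SL_2$ act on the Frobenius twist of its natural module, and let $v=(1,a)$ with $a\notin k^p$. Then $R_0=k[g_{11}^p+ag_{12}^p,\ g_{21}^p+ag_{22}^p]$, so $R_1=A$ and $\wt V=G$. The origin lies in the orbit closure of $v$, but no $k$-cocharacter leads there, and it has no preimage in $\wt V$.
\end{exmp}

\section{$G$-Complete Reducibility}\label{s:cr}

\subsection{Optimal cocharacters}
Let $Z$ be the complement of the open orbit in $\wt V$, and let $I\subseteq k[\wt V]$ be its radical ideal (the unit ideal if $Z$ is empty). For $\lambda\in\Lambda_k(v)=\Lambda_k(\wt v)$, put
\[
\mu(\lambda)=\min_{f\in I}\ \ord_t f(\lambda(t)\cdot\wt v)\in\mathbb Z_{\geq0}.
\]
Reducedness is preserved by separable extensions, so $\mu(\lambda)$ is unchanged by them.

\begin{lem}\label{zero}
For $\lambda\in\Lambda_k(v)$ the following are equivalent: {\rm(a)} $\mu(\lambda)=0$; {\rm(b)} $\lambda$ splits $v$; {\rm(c)} $v_\lambda\in G(k)\cdot v$.
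\end{lem}

\begin{proof}
Condition (a) says that $\wt v_\lambda\notin Z$. In that case $\lambda$ splits $\wt v$ by Lemma \ref{split}, and applying $\pi$ gives (b). Clearly (b) implies (c). If $v_\lambda=g\cdot v$ with $g\in G(k)$, then $\wt v_\lambda=g\cdot\wt v$ by Proposition \ref{smooth}(ii), so (a) holds.
\end{proof}

Choose finite-dimensional $G$-submodules $M$ and $N$ of $k[\wt V]$ such that $M$ generates the algebra and $N$ generates the ideal $I$. They define equivariant maps $\alpha:\wt V\to M^*$ and $\beta:\wt V\to N^*$. Fix a maximal split torus $T$ of $G$. For $g\in G(k)$, let $A_g$ and $B_g$ be the sets of $T$-weights occurring in $\alpha(g\cdot\wt v)$ and $\beta(g\cdot\wt v)$. Then $B_g\ne\varnothing$, and for $\nu\in Y(T)$ we have
\begin{equation}\label{shape}
\begin{gathered}
g^{-1}\cdot\nu\in\Lambda_k(v)\iff\chi(\nu)\geq0\text{ for all }\chi\in A_g,\\
\text{and in that case}\quad\mu(g^{-1}\cdot\nu)=\min_{\chi\in B_g}\chi(\nu).
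\end{gathered}
\end{equation}
Only finitely many pairs $(A_g,B_g)$ occur. Moreover, $\mu$ is constant on classes, since $P_\lambda$ preserves the filtration of $N^*$ defined by $\lambda$.

Put $c_k=\sup\mu(\lambda)/\|\lambda\|$, taken over non-zero $\lambda\in\Lambda_k(v)$, with $c_k=0$ if there are none. By Lemma \ref{zero}, $v$ is $G$-cr over $k$ if and only if $c_k=0$. When $c_k>0$, an indivisible $\lambda$ attaining $c_k$ is called \emph{optimal}.

\begin{thm}\label{opt}
We have $c_K=c_k$ for every separable extension $K/k$. If $v$ is not $G$-cr over $k$, then optimal cocharacters exist and form a single class. An optimal $\lambda$ has the following properties.
\begin{itemize}
\item[(i)] For all $\nu\in\Lambda_k(v)$ we have $c_k\,(\lambda,\nu)\geq\|\lambda\|\,\mu(\nu)\geq0$.
\item[(ii)] For every separable extension $K/k$, the cocharacter $\lambda$ is optimal over $K$, the limit $v_\lambda$ lies outside $G(K)\cdot v$, and $G_v(K)\subseteq P_\lambda(K)$.
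\item[(iii)] Given a $k$-torus $S$ of $G_v$, one can choose $\lambda$ to commute with $S$.
\end{itemize}
\end{thm}

\begin{proof}
We begin with Kempf's convexity argument \cite{kempf}. Suppose $c_k>0$. By \eqref{shape}, $1/c_k$ is the least norm of a point in one of the finitely many rational polyhedra
\[
\{\nu\in Y(T)\otimes\mathbb R\mid \chi(\nu)\geq0\ (\chi\in A_g),\ \ \chi(\nu)\geq1\ (\chi\in B_g)\}.
\]
The point of least norm in a non-empty rational polyhedron is rational, so an optimal $\lambda$ exists. Given $\nu\in\Lambda_k(v)$, replace $\lambda$ and $\nu$ by commuting members of their classes. Then \eqref{shape} gives, for $m\geq1$,
\[
mc_k\|\lambda\|+\mu(\nu)\leq\mu(m\lambda+\nu)\leq c_k\|m\lambda+\nu\| .
\]
Letting $m\to\infty$ yields (i). If $\nu$ is optimal too, then (i) and the Cauchy--Schwarz inequality force $\nu=\lambda$. So the optimal class is unique. The group $G_v(k)$ fixes $\wt v$, so it preserves $\mu$ and hence the optimal class. It therefore normalizes $P_\lambda$, and so lies in $P_\lambda(k)$.

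Clearly $c_k\leq c_K$ for separable $K/k$. Suppose $c_{k_s}>0$. The optimal class over $k_s$ is Galois-stable by uniqueness, so its parabolic subgroup $P$ is defined over $k$. Let $T'$ be any maximal $k$-torus of $P$. The class has exactly one member in $Y_{k_s}(T')$, which is therefore defined over $k$. Hence $c_k=c_{k_s}$. If $S$ is a $k$-torus of $G_v$, then $S(k_s)\subseteq P(k_s)$, so we may take $T'\supseteq S$. This proves (iii).

For a general separable extension $K/k$, the extension $K_s/k_s$ is separable. So in proving $c_K=c_k$ we may now assume that $k=k_s$, and then $T$ is a maximal torus. The elements $g$ with prescribed $(A_g,B_g)$ form a locally closed $k$-subscheme of $G$. If it has a $K$-point, then the closure in it of the image of that point has separable function field. This closure is generically smooth, and so has a $k$-point. Thus the same pairs occur over $k$ and over $K$, and $c_K=c_k$. Part (ii) follows by applying Lemma \ref{zero} and the first paragraph over $K$.
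\end{proof}

\subsection{Complete reducibility, strong reductivity and closed orbits}

\begin{thm}\label{main}
Let $k$ be any field and let $v\in V(k)$. The following are equivalent:
\begin{itemize}
\item[(i)] $v$ is $G$-cr over $k$;
\item[(ii)] $v$ is strongly reductive over $k$;
\item[(iii)] $G(k)\cdot v$ is cocharacter-closed over $k$;
\item[(iv)] $v$ is $G$-cr over $K$ for some (equivalently, every) separable extension $K/k$;
\item[(v)] $G(K)\cdot v$ is closed in $V(K)$ in the valuation topology, for some (equivalently, every) separable extension $K/k$ that is complete for a non-trivial discrete valuation.
\end{itemize}
In {\rm(v)} one may always take $K=k((t))$, and one may take $K=k$ if $k$ is a non-archimedean local field.
\end{thm}

The equivalence of (i) and (iii) is already in \cite[Cor.~5.1]{BHMR1}.

\begin{proof}
Lemma \ref{zero} shows that (i) and (iii) are equivalent, and Theorem \ref{opt} that (i) and (iv) are. Let $S$ be a maximal $k$-torus of $G_v$. If (i) holds and $\lambda\in\Lambda_k(v)$ commutes with $S$, then the $k$-torus $S\lambda(\mathbb G_m)$ fixes $v_\lambda\in G(k)\cdot v$. So it has dimension at most $\dim S$, and (ii) follows. If (i) fails, then Theorem \ref{opt} gives $\lambda\in\Lambda_k(v)$ that commutes with $S$ and does not fix $v$, so (ii) fails.

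In view of (iv), it remains to show that when $k$ itself is complete, $v$ is $G$-cr over $k$ if and only if $G(k)\cdot v$ is closed. Let $\mathfrak o$ be the valuation ring and $\varpi$ a uniformizer. If the orbit is closed, then it contains $v_\lambda=\lim_m\lambda(\varpi^m)\cdot v$ for each $\lambda\in\Lambda_k(v)$, so (iii) holds.

Conversely, let $v$ be $G$-cr over $k$, and suppose $g_m\cdot v\to w$ with $g_m\in G(k)$. By Proposition \ref{smooth}(iii), $g_m\cdot\wt v$ converges to some $\wt w\in\wt V(k)$ above $w$. If $\wt w\notin Z$, then the orbit map $G\to\wt V$ of $\wt w$ is smooth. By the implicit function theorem, $G(k)\cdot\wt w$ is then open in $\wt V(k)$. So it contains some $g_m\cdot\wt v$, and $w\in G(k)\cdot v$.

Suppose instead that $\wt w\in Z$, that is, $\beta(\wt w)=0$. We derive a contradiction by adapting the classical proof of the Hilbert--Mumford Theorem via the Cartan decomposition (cf.\ \cite{birkes}). By (iv) we may make a finite separable extension and assume that $G$ is split. The Cartan decomposition \cite[4.4.3]{BT} gives
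\[
g_m=h_m\,\nu_m(\varpi)\,b_m,\qquad h_m,b_m\in G(\mathfrak o),\quad \nu_m\in Y(T).
\]
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Let $K$ be the field of bounded sequences in $k$ modulo those tending to $0$ along $\omega$. Then $K/k$ is separable; in characteristic $p$ this follows from \eqref{estimate} and Mac Lane's criterion. The sequence $(b_m)$ defines an element $b\in G(K)$.

As $G(\mathfrak o)$ is bounded, the sequence $\nu_m(\varpi)\cdot\alpha(b_m\cdot\wt v)$ is bounded, and $\nu_m(\varpi)\cdot\beta(b_m\cdot\wt v)\to0$. For $\chi\in A_b$, the $\chi$-component of $\alpha(b_m\cdot\wt v)$ stays away from $0$ along $\omega$, so $\chi(\nu_m)$ is bounded below along $\omega$. Likewise $\chi(\nu_m)\to+\infty$ along $\omega$ for $\chi\in B_b$. Hence there is no relation
\[
\sum_{\chi\in A_b}r_\chi\chi+\sum_{\chi\in B_b}s_\chi\chi=0
\]
with all coefficients non-negative and some $s_\chi>0$. By Farkas' Lemma, there is $\nu\in Y(T)$ that is non-negative on $A_b$ and positive on $B_b$. By \eqref{shape}, $c_K>0$. This contradicts $c_K=c_k=0$.
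\end{proof}

Part (i) of the next result was known for split $S_0$ \cite[Thm.~5.4]{BHMR1}. Both parts were known when the reduced stabilizer is defined over $k$ \cite[Thm.~1.5]{BHMR1}. We say that a $G(k)$-orbit in $V(k)$ \emph{degenerates} to another if the second can be reached from the first by finitely many successive limits along $k$-cocharacters.

\begin{cor}\label{levi}
\begin{itemize}
\item[(i)] Let $S_0$ be a $k$-torus of $G_v$. Then $v$ is $G$-cr over $k$ if and only if it is $C_G(S_0)$-cr over $k$.
\item[(ii)] Degeneration is a partial order on the set of $G(k)$-orbits in $V(k)$.
\end{itemize}
\end{cor}

\begin{proof}
(i). Choose a maximal $k$-torus $S\supseteq S_0$ of $G_v$. Since $C_G(S)\subseteq C_G(S_0)$, strong reductivity with respect to $S$ means the same for both groups.

(ii). Consider a chain of limits and $G(k)$-translations from $v$ back to $v$. By Proposition \ref{smooth}(ii), it lifts to a chain from $\wt v$ back to $\wt v$. As $Z$ is closed and $G$-stable, the lifted chain never meets $Z$. By Lemma \ref{split}, all its terms lie in $G(k)\cdot\wt v$.
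\end{proof}

\subsection{Subgroups}\label{sub:subgroups}
Let $H$ be a closed $k$-subgroup scheme of $G$. We use a version of the generic tuples of \cite{BMRT}. Embed $G$ in $\GL_n$, and let $v_H$ be an ordered basis of the smallest linear $k$-subspace of the matrix algebra $\mathrm M_n$ that contains the subscheme $H$. We regard $v_H$ as a $k$-point of a power of $\mathrm M_n$, on which $G$ acts by conjugation. Then $G_{v_H}$ is the centralizer $C_G(H)$, and $\lambda\in\Lambda_k(v_H)$ if and only if $H\subseteq P_\lambda$. If $H$ is topologically generated by $h_1,\dots,h_r\in G(k)$, then $(h_1,\dots,h_r)\in G^r$ has the same two properties and may serve as $v_H$.

\begin{cor}\label{subgroups}
Let $S$ be a maximal $k$-torus of $C_G(H)$. The following are equivalent:
\begin{itemize}
\item[(i)] $H$ is $G$-cr over $k$;
\item[(ii)] $H$ lies in no proper parabolic $k$-subgroup of $C_G(S)$;
\item[(iii)] $H$ is $G$-cr over some (equivalently, every) separable extension of $k$;
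\item[(iv)] the $G(k((t)))$-orbit of $v_H$ is $t$-adically closed.
\end{itemize}
\end{cor}

\begin{proof}
A cocharacter $\lambda$ splits $v_H$ exactly when $H$ lies in a Levi $k$-subgroup of $P_\lambda$. The maximal central torus of $C_G(S)$ contains $S$ and centralizes $H$, so it equals $S$. Hence a cocharacter of $C_G(S)$ defines a proper parabolic subgroup of $C_G(S)$ exactly when it does not take values in $S$. Now apply Theorem \ref{main} to $v_H$.
\end{proof}

For $k=\overline k$, the equivalence of (i) and (ii) is \cite[Thm.~3.1]{BMR}.

\subsection{Normalizers and centralizers}
The treatment of normalizers in \cite{BMR} uses the reductivity of the stabilizer of a point with closed orbit. Over an imperfect field the stabilizer of a $G$-cr point need not be reductive, and the next lemma takes the place of that fact.

\begin{lem}\label{central}
Suppose $k=k_s$ and $v$ is $G$-cr over $k$. Put $C=G_v(k)$. If $\lambda\in Y_k(G)$ fixes $v$ and $C\subseteq P_\lambda$, then $C\subseteq L_\lambda$.
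\end{lem}

\begin{proof}
We may assume $\lambda\neq0$. By \eqref{limit}, $c_\lambda(C)\subseteq C$. So it suffices to show that any $u\in C\cap U_\lambda$ is trivial.

The cocharacters $-\lambda$ and $u\cdot(-\lambda)$ fix $v$. Choose commuting members $\nu_1,\nu_2$ of their classes. Since $P_\lambda(k)$ preserves the function $(\lambda,\cdot)$, we have $(\lambda,\nu_i)=-\|\lambda\|^2$. Embedding $V$ in a $G$-module and taking weight components, we see that
\[
w:=v_{\nu_1+\nu_2}=(v_{\nu_1})_{\nu_2}=(v_{\nu_2})_{\nu_1}
\]
exists and is fixed by $\nu_1$ and $\nu_2$. The point $v_{\nu_i}$ lies in $U_{\nu_i}(k)\cdot v$, and it is $L_{\nu_i}$-cr by Corollary \ref{levi}(i). So $w=g_i\cdot v$ for some $g_i\in P_{\nu_i}(k)$, for $i=1,2$.

Put $\eta_i=g_1^{-1}\cdot\nu_i$. Then $\eta_1$ is in the class of $\nu_1$. Also $\eta_2$ is conjugate, by $g_1^{-1}g_2\in C\subseteq P_\lambda$, to the member $g_2^{-1}\cdot\nu_2$ of the class of $\nu_2$. Hence $(\lambda,\eta_i)=-\|\lambda\|^2$ for $i=1,2$. The $\eta_i$ commute and fix $v$, so they lie in one maximal torus of $P_\lambda$. The corresponding apartment contains the class of $\lambda$, and so
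\[
(\lambda,\eta_1+\eta_2)=-2\|\lambda\|^2 .
\]
Thus $\|\nu_1+\nu_2\|=\|\eta_1+\eta_2\|\geq2\|\lambda\|$. As $\|\nu_i\|=\|\lambda\|$, this forces $\nu_1=\nu_2$. So $u$ normalizes $P_{-\lambda}$, and $u\in P_{-\lambda}\cap U_\lambda=1$.
\end{proof}

\begin{thm}\label{cent}
Let $H$ be a smooth $k$-subgroup that is $G$-cr over $k$, and let $C$ be the closure of $C_G(H)(k_s)$. Then $C$ is $G$-cr over $k$, and so is every smooth $k$-subgroup $M$ with $HC\subseteq M\subseteq N_G(H)$.
\end{thm}

\begin{proof}
By Corollary \ref{subgroups} we may assume $k=k_s$. Let $P$ be a parabolic $k$-subgroup containing $HC$. Then $P=P_\lambda$ for some $\lambda$ centralizing $H$, and $C\subseteq L_\lambda$ by Lemma \ref{central} applied to $v_H$.

Suppose that $M\subseteq P$ and $m\in M(k)$. Then $m\cdot\lambda$ takes values in $C$, so it commutes with $\lambda$. It is also in the class of $\lambda$, so $m\cdot\lambda=\lambda$. Hence $M\subseteq L_\lambda$, and $M$ is $G$-cr over $k$.

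If $C$ is not $G$-cr over $k$, take for $P$ the parabolic subgroup of an optimal cocharacter for $v_C$. Then $P$ contains $C$, but no Levi $k$-subgroup of $P$ does. As $H(k)$ fixes $v_C$, Theorem \ref{opt}(ii) gives $H\subseteq P$. This contradicts the first paragraph.
\end{proof}

Uchiyama asked whether centralizers inherit complete reducibility over $k$, and proved the assertion about $C$ when $C$ is pseudo-reductive \cite[Open Problem~1.4, Thm.~1.5]{uchiyama}. Theorem \ref{cent} removes that hypothesis. It makes no claim about the reduced geometric centralizer when that group is not defined over $k$.

\section{$G$-Complete Reducibility and Buildings}\label{s:build}

\subsection{Destabilizing loci}
The inequalities in \eqref{shape} make sense for real $\nu$. They define a convex subset $\Sigma_k(v)$ of $\Delta_k(G)$, the \emph{destabilizing locus} of $v$. It is closed, because any two points share an apartment and only finitely many sets $A_g$ occur. It need not be a subcomplex.

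\begin{thm}\label{centre}
If $v$ is $G$-cr over $k$, then $\Sigma_k(v)$ is completely reducible. Otherwise $\Sigma_k(v)$ has a point that lies within $\pi/2$ of all its points and is fixed by all its isometries.
\end{thm}

\begin{proof}
Suppose $v$ is $G$-cr over $k$. Let $x\in\Sigma_k(v)$ lie in the apartment of a torus $T'$. Choose $\lambda\in Y(T')$ such that each root, and each weight of $M^*$, has the same sign ($+$, $-$ or $0$) on $\lambda$ as on $x$. Then $\lambda\in\Lambda_k(v)$, so $\lambda$ fixes $u\cdot\wt v$ for some $u\in U_\lambda(k)$. The weights occurring in $\alpha(u\cdot\wt v)$ then vanish on $x$. So $u^{-1}\cdot(-x)$ lies in $\Sigma_k(v)$, and it is opposite to $u^{-1}\cdot x=x$.

Otherwise, Theorem \ref{opt}(i) shows that $\Sigma_k(v)$ lies within $\pi/2$ of the optimal direction. By \cite[Prop.~1.4]{BL}, a complete finite-dimensional CAT(1) space of radius at most $\pi/2$ has a circumcentre that is fixed by all its isometries.
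\end{proof}

The passage from a function such as $\mu$ to a centre is known, see \cite{BMRstrong} and \cite[\S2]{RC2}. What is new is the existence of $\mu$ over every field.

\subsection{General convex subsets}
The \emph{radius} of a metric space $\Sigma$ is $\inf_{x\in\Sigma}\sup_{y\in\Sigma}d(x,y)$. Kleiner and Leeb asked whether a convex subset of a spherical building with radius greater than $\pi/2$ must itself be a spherical building \cite[Question~1.5]{KL}.

\begin{thm}\label{counter}
Let $G=\SL_2^4$, over a field $k$ with at least three elements. There is a compact convex subset $\Sigma$ of $\Delta_k(G)$, a finite union of spherical polyhedra, whose radius exceeds $\pi/2$ and which has a point with no opposite in $\Sigma$. In particular, $\Sigma$ is not a building.
\end{thm}

The vector building of $\SL_2$ is a union of half-lines, or \emph{legs}, indexed by $\mathbb P^1(k)$ and glued at $0$. The space $X=X_k(G)$ is a product of four copies of it. Sums and inner products are computed factor by factor, any two legs forming a line.

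In each factor choose four legs and label them $1,2,3,4$. Let $X_0\subseteq X$ be the set of points using only these legs. In the $j$th factor call leg $j$ \emph{positive} and the other three \emph{negative}. A point $x\in X_0$ is then given by signed coordinates $(x_1,\dots,x_4)\in\mathbb R^4$ together with the label of the leg of each negative coordinate.

A \emph{pattern} is a map without fixed points from a subset of $\{1,2,3,4\}$ to $\{1,2,3,4\}$. We order patterns by extension, and call two of them \emph{compatible} if they agree wherever both are defined. The labels of the negative coordinates of $x\in X_0$ form a pattern $\tau(x)$.

Put $\sigma(x)=x_1+x_2+x_3+x_4$. Let $\Phi$ consist of the following linear forms, each with an attached pattern:
\[
\begin{array}{lll}
f_{ja}=32x_j+11x_a, & \{j\mapsto a\}, & j\neq a;\\[2pt]
g_{am}=6x_i+6x_j-13x_m,\quad & \{i\mapsto a,\ j\mapsto a\},\quad & \{i,j,a,m\}=\{1,2,3,4\}.
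\end{array}
\]
Let $\Phi_\tau$ be the set of forms whose pattern is contained in $\tau$. For $\tau\neq\varnothing$ put $M_\tau=\min_{\phi\in\Phi_\tau}\phi$. Let $O_\tau\subseteq\mathbb R^4$ be the closed orthant on which $x_j\leq0$ for $j$ in the domain of $\tau$ and $x_j\geq0$ for the other $j$.

\begin{lem}\label{dominate}
Let $\tau\neq\varnothing$, and let $\phi\in\Phi\setminus\Phi_\tau$ have pattern compatible with $\tau$. Then $\phi(x)>M_\tau(x)$ for every non-zero $x\in O_\tau$ with $\sigma(x)=0$.
\end{lem}

\begin{proof}
Let $D$ be the domain of $\tau$. The pattern of $\phi$ is defined at some index outside $D$, so $|D|\leq3$. The whole configuration is symmetric under permutations of $\{1,2,3,4\}$.

\emph{Case $D=\{j\}$.} Write $x_j=-q<0$. The other coordinates lie in $[0,q]$, so $M_\tau\leq-21q$. Every $f_{ia}$ with $i\neq j$ is at least $-11q$, and every $g_{am}$ is at least $-19q$.

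\emph{Case $D=\{2,3,4\}$.} Here $x_1>0$, and $f_{1a}\geq21x_1>11x_1\geq M_\tau$. If $\phi=g_{am}$, then its pattern is defined on some pair $\{1,j\}$, with $\tau(j)=a$ and $\{j,a,m\}=D$. Using $\sigma(x)=0$, we get
\[
g_{am}-M_\tau\geq g_{am}-f_{ja}=-32x_j-17x_a-19x_m>0 .
\]

\emph{Case $D=\{2,3\}$.} Write $x=(x_1,-q,-r,x_4)$, so that $x_1+x_4=q+r>0$. We claim first that
\begin{equation}\label{claim}
M_\tau<-11\max(q,r).
\end{equation}
For this we may assume $q\geq r$. If $\tau(2)=3$, then $M_\tau\leq f_{23}\leq-32q$. Otherwise we may assume $\tau(2)=1$. If $\tau(3)\neq1$, then $f_{3\tau(3)}\leq-32r+11x_4$, so
\[
3M_\tau\leq2f_{21}+f_{3\tau(3)}\leq-64q-32r+22(q+r)\leq-42q .
\]
If $\tau(3)=1$, then $g_{14}\in\Phi_\tau$, and
\[
17M_\tau\leq6f_{21}+11g_{14}\leq6(-21q+11r)+11(-6q-6r)=-192q<-187q .
\]
This proves \eqref{claim}. We now drop the assumption $q\geq r$.

The forms $f_{1a}$ and $f_{4a}$, and the forms $g_{am}$ with $m\in\{2,3\}$, are all at least $-11\max(q,r)$. So \eqref{claim} deals with them. Up to symmetry, the only remaining possibility is $\phi=g_{34}$, and then compatibility gives $\tau(2)=3$. In this case $g_{34}\geq-19q-13r$, while
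\[
4M_\tau\leq3f_{23}+f_{3\tau(3)}\leq3(-32q-11r)+(11q-21r)=-85q-54r<4(-19q-13r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Write $|x|=\sum_j|x_j|$. By Lemma \ref{dominate}, compactness and homogeneity, there is $\eta>0$ such that, for all $\tau$ and $\phi$ as in that lemma,
\begin{equation}\label{near}
\phi(x)\geq M_\tau(x)\quad\text{whenever }x\in O_\tau\text{ and }|\sigma(x)|\leq\eta|x| .
\end{equation}
Fix $0<\varepsilon<\min(\eta/32,\,1/13)$. Then all four coefficients of each form $\sigma+\varepsilon\phi$ are positive. Define a cone
\[
\CC=\{x\in X_0\mid\sigma(x)+\varepsilon\phi(x)\geq0\text{ for all }\phi\in\Phi_{\tau(x)}\},
\]
and let $\Sigma=\CC\cap\Delta_k(G)$.

\emph{Step 1: $\Sigma$ is compact and polyhedral.} For an everywhere defined pattern $\ell$, the set $E_\ell=\{x\in X_0\mid\tau(x)\subseteq\ell\}$ is an apartment, which the coordinates identify with $\mathbb R^4$. These finitely many apartments cover $X_0$. It suffices to show that
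\begin{equation}\label{apartment}
\CC\cap E_\ell=\{x\in E_\ell\mid\sigma(x)+\varepsilon\phi(x)\geq0\text{ for all }\phi\in\Phi_\ell\}.
\end{equation}
The inclusion $\supseteq$ is clear. For the other, let $x\in\CC\cap E_\ell$, put $\tau=\tau(x)$, and let $\phi\in\Phi_\ell\setminus\Phi_\tau$. If $\tau=\varnothing$, then all $x_j\geq0$ and the required inequality holds. Otherwise $\sigma(x)+\varepsilon M_\tau(x)\geq0$. If $|\sigma(x)|\leq\eta|x|$, we conclude by \eqref{near}. If $|\sigma(x)|>\eta|x|$, then $\sigma(x)+\varepsilon\phi(x)$ and $\sigma(x)+\varepsilon M_\tau(x)$ both have the sign of $\sigma(x)$, since every form in $\Phi$ is bounded by $32|x|$ in absolute value. This proves \eqref{apartment}.

\emph{Step 2: $\Sigma$ is convex.} We show that $x+z\in\CC$ for $x,z\in\CC$. By \eqref{apartment} and the positivity of the coefficients, a point stays in $\CC$ when one of its negative coordinates is replaced by its absolute value. Suppose $x_j$ and $z_j$ are negative and lie on different legs, with $|x_j|\geq|z_j|$, say. The $j$th component of $x+z$ has length $|x_j|-|z_j|$ and lies on the leg of $x_j$. This remains true when $z_j$ is replaced by $|z_j|$. After making such a replacement for each offending $j$, we may assume that $x$ and $z$ lie in a common $E_\ell$. Then $x+z\in\CC$ by \eqref{apartment}.

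\emph{Step 3: a point without an opposite.} The point $(1,1,1,1)$ lies in $\CC$. Each of its opposites in $X_0$ has coordinates $(-1,-1,-1,-1)$, where all the forms $\sigma+\varepsilon\phi$ are negative. So none of them lies in $\CC$.

\emph{Step 4: the radius.} For $1\leq a\leq4$, let $y_a\in X_0$ have $a$th coordinate $3-\varepsilon/2$, and let each of its other coordinates be $-1$, on the leg labelled $a$. Then $\Phi_{\tau(y_a)}$ consists of the forms $f_{ja}$ and $g_{am}$ with this $a$, and
\[
\sigma(y_a)=-\varepsilon/2,\qquad f_{ja}(y_a)=1-11\varepsilon/2>1/2,\qquad g_{am}(y_a)=1 .
\]
So $y_a\in\CC$.

In each factor of $X$, the points $y_1,\dots,y_4$ lie on four different legs, with lengths $3-\varepsilon/2,1,1,1$ in some order. Take a unit vector in that factor and add up its inner products with these four points. The result is $-\varepsilon/2$ if the vector is on the positive leg, and at most $-4+\varepsilon/2$ if it is on any other leg. Hence
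\[
\sum_{a=1}^4(z,y_a)\leq-\frac{\varepsilon}{2}\,\|z\|\qquad\text{for all }z\in X .
\]
As $\|y_a\|<4$, for every $z\in\Delta_k(G)$ there is an $a$ with $\cos d(z,y_a/\|y_a\|)\leq-\varepsilon/32$. So the radius of $\Sigma$ exceeds $\pi/2$, even if centres outside $\Sigma$ are allowed.
\end{proof}

\begin{rems}
(i). The inclusion $\SL_2^4\subseteq\mathrm{Sp}_8$ identifies $X$ isometrically with a convex subset of $X_k(\mathrm{Sp}_8)$. So $\Sigma$ also gives a counterexample in an irreducible building.

(ii). By Theorem \ref{centre}, $\Sigma$ is not the destabilizing locus of any point.

(iii). The positive orthant gives the only chamber contained in $\Sigma$. Its barycentre is therefore fixed by every automorphism of the building that stabilizes $\Sigma$. So Theorem \ref{counter} does not contradict the fixed-point form of the strong Centre Conjecture. It does show that this form cannot be proved by bounding the radius by $\pi/2$. Also, $\Sigma$ is not a subcomplex, and we do not decide the question of Kleiner and Leeb for subcomplexes.
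\end{rems}

\section{The Non-Connected Case}\label{s:noncon}

Now let $G$ be a smooth affine $k$-group with $G^0$ reductive. The definitions of Section \ref{s:prelim} for points make sense unchanged.

\begin{prop}
Theorem \ref{main} holds for $G$.
\end{prop}

\begin{proof}
Conditions (i), (ii) and (iv) involve only $G^0$. The orbit $G(k)\cdot v$ is a finite union of $G^0(k)$-orbits, which $G(k)$ permutes transitively, and likewise over $K$. So (iii) and (v) for $G^0$ imply the same conditions for $G$. Conversely, suppose $G(k)\cdot v$ is cocharacter-closed. By Corollary \ref{levi}(ii), one of its finitely many $G^0(k)$-orbits degenerates to no other. That orbit is cocharacter-closed, hence so are all of them. Finally, (v) for $G$ implies (iii) for $G$ over $K$, as in the proof of Theorem \ref{main}, and hence (iv).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} A.~Balser, A.~Lytchak, \emph{Centers of convex subsets of buildings}, Ann. Global Anal. Geom. 28 (2005), 201--209.

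\bibitem{BHMR1} M.~Bate, S.~Herpel, B.~Martin, G.~R\"ohrle, \emph{Cocharacter-closure and the rational Hilbert--Mumford Theorem}, Math. Z. 287 (2017), 39--72.

\bibitem{BHMR2} M.~Bate, S.~Herpel, B.~Martin, G.~R\"ohrle, \emph{Cocharacter-closure and spherical buildings}, Pacific J. Math. 279 (2015), 65--85.

\bibitem{BMR} M.~Bate, B.~Martin, G.~R\"ohrle, \emph{A geometric approach to complete reducibility}, Invent. Math. 161 (2005), 177--218.

\bibitem{BMRsep} M.~Bate, B.~Martin, G.~R\"ohrle, \emph{Complete reducibility and separable field extensions}, C. R. Math. Acad. Sci. Paris 348 (2010), 495--497.

\bibitem{BMRstrong} M.~Bate, B.~Martin, G.~R\"ohrle, \emph{The strong Centre Conjecture: an invariant theory approach}, J. Algebra 372 (2012), 505--530.

\bibitem{edifices} M.~Bate, B.~Martin, G.~R\"ohrle, \emph{Edifices: building-like spaces associated to linear algebraic groups}, Innov. Incidence Geom. 20 (2023), 79--134.

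\bibitem{BMRT} M.~Bate, B.~Martin, G.~R\"ohrle, R.~Tange, \emph{Closed orbits and uniform $S$-instability in geometric invariant theory}, Trans. Amer. Math. Soc. 365 (2013), 3643--3673.

\bibitem{birkes} D.~Birkes, \emph{Orbits of linear algebraic groups}, Ann. of Math. 93 (1971), 459--475.

\bibitem{bremigan} R.~Bremigan, \emph{Quotients for algebraic group actions over non-algebraically closed fields}, J. Reine Angew. Math. 453 (1994), 21--47.

\bibitem{BT} F.~Bruhat, J.~Tits, \emph{Groupes r\'eductifs sur un corps local, I}, Publ. Math. IH\'ES 41 (1972), 5--251.

\bibitem{CGP} B.~Conrad, O.~Gabber, G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem{hess} W.~Hesselink, \emph{Uniform instability in reductive groups}, J. Reine Angew. Math. 303/304 (1978), 74--96.

\bibitem{jacobson} N.~Jacobson, \emph{Lectures in abstract algebra, III}, Van Nostrand, 1964.

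\bibitem{kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978), 299--316.

\bibitem{KL} B.~Kleiner, B.~Leeb, \emph{Rigidity of invariant convex sets in symmetric spaces}, Invent. Math. 163 (2006), 657--676.

\bibitem{LRC} B.~Leeb, C.~Ramos-Cuevas, \emph{The center conjecture for spherical buildings of types $F_4$ and $E_6$}, Geom. Funct. Anal. 21 (2011), 525--559.

\bibitem{MT} B.~M\"uhlherr, J.~Tits, \emph{The center conjecture for non-exceptional buildings}, J. Algebra 300 (2006), 687--706.

\bibitem{parreau} A.~Parreau, \emph{Espaces de repr\'esentations compl\`etement r\'eductibles}, J. London Math. Soc. 83 (2011), 545--562.

\bibitem{RC} C.~Ramos-Cuevas, \emph{The center conjecture for thick spherical buildings}, Geom. Dedicata 166 (2013), 349--407.

\bibitem{RC2} C.~Ramos-Cuevas, \emph{Subcomplexes and fixed point sets of isometries of spherical buildings}, arXiv:1408.3017.

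\bibitem{rich} R.~W.~Richardson, \emph{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. 57 (1988), 1--35.

\bibitem{rousseau} G.~Rousseau, \emph{Immeubles sph\'eriques et th\'eorie des invariants}, C. R. Acad. Sci. Paris 286 (1978), 247--250.

\bibitem{serre} J.-P.~Serre, \emph{Compl\`ete r\'eductibilit\'e}, S\'eminaire Bourbaki, Exp.~932, Ast\'erisque 299 (2005), 195--217.

\bibitem{uchiyama} T.~Uchiyama, \emph{Complete reducibility of subgroups of reductive algebraic groups over nonperfect fields II}, arXiv:1512.04616.

\end{thebibliography}

\end{document}
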